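\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Nb}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title{The cut time controls the metric of a spacetime with timelike Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that lower bounds for the timelike Ricci curvature and for the cut time near an observer yield a chart of definite size in which the metric is bounded in $C^{1/2}\cap H^1$. No bound on the curvature tensor, no foliation and no field equation is assumed. This is the Lorentzian counterpart of the theorem of Anderson and Cheeger. Unlike in the Riemannian case, the exponent $1/2$ cannot be improved, even in vacuum. We deduce a local compactness theorem for spacetimes, in which the Ricci bound passes to the limit. We also prove an extension theorem. If the geodesics near an incomplete timelike geodesic of a globally hyperbolic spacetime remain maximizing and have expansion bounded below, then the spacetime has a continuous extension with square integrable Christoffel symbols. Thus, under the strong energy condition, a singularity in the sense of Christodoulou's formulation of strong cosmic censorship forces loss of maximality or unbounded focusing.
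\end{abstract}

\tableofcontents

\section{Introduction}

The cut time of a geodesic is the time at which it stops realizing the distance. On a complete Riemannian manifold it is locally Lipschitz where it is finite, as shown by Itoh and Tanaka \cite{IT} and by Li and Nirenberg \cite{LN}. Metsch \cite{Metsch} recently obtained the analogous result for timelike directions in globally hyperbolic spacetimes. In these theorems a given smooth metric controls the cut time. The opposite direction is one of the foundations of Riemannian convergence theory. Anderson and Cheeger \cite{AC} showed that lower bounds for the Ricci curvature and for the cut time give charts of definite size in which the metric is bounded in $C^\alpha$ for every $\alpha<1$; see \cite{HZ} for recent work on non-smooth spaces.

For spacetimes, a lower bound on the timelike Ricci curvature is the natural assumption, since it is what the strong energy condition provides. Yet no counterpart of \cite{AC} seems to be known. The regularity and compactness theorems of Anderson \cite{Anderson}, Chen and LeFloch \cite{CL1,CL2} and Reintjes and Temple \cite{RT} assume bounds on the full curvature tensor. The precompactness theorem for spacetimes of Mondino and S\"amann \cite{MS} assumes control of a Cauchy surface and of the growth of the spatial metrics. There are two obstacles. The Lorentz group is not compact, so that every estimate has to refer to an observer. More seriously, the proof in \cite{AC} is elliptic, and gravitational waves show that the Ricci tensor of a spacetime gives no elliptic control of its metric.

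Our main result, Theorem \ref{thmA}, is that the cut time nevertheless controls the metric, in $C^{1/2}\cap H^1$. Gravitational waves show that the exponent $1/2$ is optimal (Proposition \ref{propD}). As a consequence we obtain a compactness theorem (Theorem \ref{thmB}).

The class $C^0\cap H^1$ is also the one in which Christodoulou \cite{Chr} formulates strong cosmic censorship, and our method applies up to the boundary of a spacetime. Tipler \cite{Tipler} and Kr\'olak \cite{Krolak} proposed to measure the strength of a singularity by the focusing of geodesics. It is then natural to ask whether a spacetime can be extended where no such focusing occurs. The extension theorems of Clarke \cite{Clarke} and R\'acz \cite{Racz} require control of the curvature tensor. The breakdown criterion of Klainerman and Rodnianski \cite{KR}, which yields smooth solutions, requires the vacuum equations and a constant mean curvature foliation with bounded deformation tensor. Theorem \ref{thmC} produces an extension of low regularity from maximality and a lower bound for one scalar, the expansion.

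We use Lorentzian distance functions as coordinates. Elliptic estimates are replaced by the quadratic term in the Raychaudhuri equation. It bounds the integral of $|\partial g|^2$ over a ball of radius $s$ by $Cs^{n-1}$, and this is exactly Morrey's condition for $C^{1/2}$. The use of this term along a single geodesic goes back to Calabi \cite{Calabi}, and the resulting control of Jacobi fields to Brocks \cite{Brocks} and Dai and Wei \cite{DW}. In a double null gauge and with angular regularity, it underlies the compactness results of Luk and Rodnianski \cite{LR}. The sign computation in Section \ref{sec:compact} is that of Green and Wald \cite{GW}, phrased with defect measures as in the work on Burnett's conjecture \cite{Burnett,HL}.

\subsection{Setting and results}

Let $(M,g)$ be a smooth spacetime of dimension $n\ge2$ with time separation $d$. An \emph{observer} is a future directed unit timelike vector. Two observers at the same point enclose the hyperbolic angle $\angle(v,w):=\operatorname{arcosh}(-g(v,w))$. We write $\Ric\ge-K$ if $\Ric(w,w)\geq-K$ for all observers $w$. The geodesic with initial velocity $w$ is $c_w$, and $\ell(w)\in(0,\infty]$ is the supremum of its domain. It is \emph{maximizing} on an interval if $d(c_w(s),c_w(t))=t-s$ for all $s<t$ in that interval. The \emph{cut time} $\rho(w)$ is the supremum of the $t$ such that $c_w$ is defined and maximizing on $[0,t]$.

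A lower bound for $\rho$ on all observers would be far too restrictive: in a globally hyperbolic spacetime it excludes null cut points altogether. We therefore impose it only near one observer.

\begin{definition}[Maximal and unfocused observers]\rm
Let $T\in T_oM$ be an observer, $r>0$ and $a\in(0,1]$.
\begin{enumerate}[(i)]
\item Suppose that $c_v$ is defined on $[-r,0]$ for every observer $v\in T_oM$ with $\angle(v,T)\le a$. We then say that $\Nb_{r,a}(T)$ \emph{is defined}. It is the set of observers $w$ at the points $c_v(-r)$, for such $v$, with $\angle(w,\dot c_v(-r))\le a$.
\item $T$ is \emph{$(r,a)$-maximal} if $\Nb_{r,a}(T)$ is defined and $c_w$ is defined and maximizing on $(-2r,2r)$ for every $w\in\Nb_{r,a}(T)$.
\item $T$ is \emph{$(r,a)$-unfocused} if these geodesics are only required to be defined and to have no pair of conjugate points on $(-2r,2r)$.
\end{enumerate}
\end{definition}

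The condition on $c_w$ in (ii) says that $\rho(\dot c_w(t))\ge2r-t$ for $|t|<2r$. Maximal observers are unfocused. In a strongly causal spacetime every observer is $(r,a)$-maximal for small $r$. Below, $\eta$ is the Minkowski metric, $B_s(y)\subseteq\R^n$ is a Euclidean ball, $B_s:=B_s(0)$, and $|\cdot|$ is the Euclidean norm of the components of a tensor.

\begin{theorem}[Control of the metric]\label{thmA}
There are constants $\delta,C>0$, depending only on $n$ and $a$, with the following property. Suppose that $\Ric\ge-r^{-2}$ and that $T\in T_oM$ is $(r,a)$-maximal. Then there is a smooth embedding $\Phi:B_{\delta r}\to M$ with $\Phi(0)=o$ and $d\Phi_0(\partial_0)=T$ such that, in this chart, $g(0)=\eta$, $|g-\eta|\le1/50$, and
\begin{align}
|g(y)-g(y')|&\le C\Big(\frac{|y-y'|}{r}\Big)^{1/2}&&\text{for all }y,y'\in B_{\delta r},\label{holder}\\
\int_{B_s(y)}\big(|\partial g|^2+|\Ric|\big)&\le C\,\frac{s^{n-1}}{r}&&\text{for all }B_s(y)\subseteq B_{\delta r}.\label{morrey}
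\end{align}
Every causal curve of $M$ with endpoints in $\Phi(B_{\delta r/C})$ stays in the chart.

If $T$ is only $(r,a)$-unfocused, there is a local diffeomorphism $\Phi$ with the same normalization such that $\Phi^*g$ satisfies the same bounds.
\end{theorem}

\begin{proposition}[Optimality of the exponent]\label{propD}
There are vacuum metrics $g_\ep$ on $(-1,1)\times\R^3$, $0<\ep<1/4$, each with a $(1/20,1)$-maximal observer at the origin, for which the following holds. Let $\Psi_\ep$ be any embeddings of a fixed ball $B_\delta$ with $\Psi_\ep(0)=0$ such that $d\Psi_\ep$ and $(d\Psi_\ep)^{-1}$ are uniformly bounded. Then there are $c,C>0$ such that the oscillation of $\Psi_\ep^*g_\ep$ on $B_{C\ep}$ is at least $c\sqrt\ep$ for all small $\ep$.
\end{proposition}

For a metric of class $C^0\cap H^1$, the tensor density $\Ric(g)\,dV_g$ is a distribution \cite{GT}. The next result describes what can happen to it in the limit.

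\begin{theorem}[Compactness]\label{thmB}
Let $(M_k,g_k)$ be $n$-dimensional spacetimes with $\Ric\ge-r^{-2}$, each with an $(r,a)$-unfocused observer. Identify $g_k$ with its pull-back to $B_{\delta r}$ given by Theorem \ref{thmA}. Along a subsequence:
\begin{enumerate}[(i)]
\item $g_k$ converges in $C^\alpha$ for all $\alpha<1/2$, and weakly in $H^1$, to a Lorentzian metric $g\in C^{1/2}\cap H^1$.
\item $\Ric(g_k)\,dV_{g_k}$ converges weakly to a tensor valued measure $\mathcal S$, and
\[
\Ric(g)\,dV_g=\mathcal S+\int_{S^{n-1}}\xi\otimes\xi\ d\nu(\cdot,\xi).
\]
Here $\nu\ge0$ is a measure on $B_{\delta r}\times S^{n-1}$, concentrated on the covectors which are null for $g$.
\end{enumerate}
In particular, $g$ satisfies $\Ric\ge-r^{-2}$ in the sense of distributions. If the $g_k$ are vacuum, then the source of $g$ is a superposition of null dusts.
\end{theorem}

For the last theorem, let $\theta_w(t)$ be the expansion at $c_w(t)$ of the geodesics issuing from $p=c_w(0)$. Before the cut time it equals $-\Box\,d(p,\cdot)$. In Minkowski space it is $(n-1)/t$. A \emph{rate} is a non-increasing function $\Theta:(0,\infty]\to[1,\infty)$ such that
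\[
\omega(s):=\int_0^s\sqrt{\Theta(t)/t}\ dt<\infty\qquad(s>0).
\]
An \emph{extension} of $(M,g)$ is a smooth connected manifold $\tilde M$ containing $M$ as a proper open subset, with a continuous time-oriented Lorentzian metric $\tilde g$ which restricts to $g$.

\begin{theorem}[Extension across an incomplete geodesic]\label{thmC}
Let $(M,g)$ be globally hyperbolic with $\Ric\ge-r^{-2}$. Let $\gamma:[0,b)\to M$, $b<\infty$, be a future inextendible unit speed timelike geodesic, and let $\Theta$ be a rate. Suppose that the following holds for $T=\dot\gamma(t_k)$ along some sequence $t_k\uparrow b$.
\begin{enumerate}[(a)]
\item $\Nb_{r,a}(T)$ is defined, and for every $w\in\Nb_{r,a}(T)$ the geodesic $c_w$ is defined and maximizing on $(-r,\min\{2r,\ell(w)\})$.
\item $\theta_w(t)\ge-\Theta(\ell(w)-t)$ for all such $w$ and $0<t<\min\{2r,\ell(w)\}$.
\end{enumerate}
Then $(M,g)$ has an extension in which $\gamma$ has a future endpoint and $\tilde g$ has, locally, modulus of continuity $C\omega$. If $\Theta$ is constant, then $\tilde g\in C^{1/2}_{loc}\cap H^1_{loc}$.
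\end{theorem}

Thus $\Theta(s)\sim s^{-\beta}$ with $0<\beta<1$ gives an extension of class $C^{(1-\beta)/2}$, and $\Theta(s)\sim s^{-1}|\log s|^{-2p}$ gives a continuous one if $p>1$. The latter corresponds, through the Raychaudhuri equation, to a shear of size $s^{-1}|\log s|^{-p}$, as in the weak null singularities of Luk \cite{Luk}. We do not claim that the extension satisfies any field equation. Taking $\Theta$ constant gives at once the following.

\begin{corollary}[Singularities force loss of maximality or focusing]
Let $(M,g)$ be globally hyperbolic with $\Ric\ge0$, and suppose that it has no extension of class $C^0\cap H^1_{loc}$. Let $\gamma$ be as above. For all $r$, $a$ and $\Lambda$, and all $t$ sufficiently close to $b$, either (a) fails for $T=\dot\gamma(t)$, or $\theta_w(s)<-\Lambda$ for some $w\in\Nb_{r,a}(T)$ and some $0<s<\min\{2r,\ell(w)\}$.
\end{corollary}

Section \ref{sec:prelim} collects the tools we use, and Section \ref{sec:jacobi} estimates Jacobi fields along a single geodesic. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{sec:metric}, \ref{sec:compact} and \ref{sec:ext}. Appendix \ref{app} contains the proof of Proposition \ref{propD}.

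\section{Preliminaries}\label{sec:prelim}

The signature is $(-,+,\dots,+)$, we put $m:=n-1$, and points of $\R^n$ are written $y=(y^0,\vec y)$. We use standard causality theory as in \cite{BEE}. In particular, a timelike geodesic which is maximizing on an open interval has no pair of conjugate points there. In a globally hyperbolic spacetime the causal relation is closed, and no inextendible causal curve stays in a compact set. By scaling we assume $r=1$, so that $\Ric\ge-1$.

Along a unit speed timelike geodesic $c$ we identify $\dot c^\perp$ with $\R^m$ by a parallel orthonormal frame. The Jacobi equation becomes $J''+RJ=0$, where $R(t)$ is symmetric with trace $\Ric(\dot c,\dot c)$. If the matrix solution $J$ has $J(s)=0$ and $J'(s)=I$, then $V=J'J^{-1}$ is a symmetric solution of $V'+V^2+R=0$ up to the first conjugate point. Any symmetric solution on an interval $(s_1,s_2)$ satisfies
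\[
(\tr V)'\le1-|V|^2\le1-(\tr V)^2/m .
\]
Comparison with $\sqrt m\coth(\,\cdot\,/\sqrt m)$, and integration, give
\begin{gather}
-\sqrt m-\frac m{s_2-t}\le\tr V(t)\le\sqrt m+\frac m{t-s_1},\label{trace}\\
\int_{t_1}^{t_2}|V|^2\,dt\le\tr V(t_1)-\tr V(t_2)+t_2-t_1 .\label{L2}
\end{gather}
We write $A_w$ for the solution along $c_w$ with $A_w(0)=0$ and $A_w'(0)=I$. Then $\theta_w=\tr(A_w'A_w^{-1})$.

Let $f$ be a smooth function with $g(\nabla f,\nabla f)=-1$, and put $X=-\nabla f$, $U=\nabla X$ and $\theta=\dv X$. Then $U$ is self-adjoint and $UX=0$. Hence $\|U\|^2:=\tr U^2$ is the squared norm of $U$ for the \emph{Riemannian} metric $g+2\,df\otimes df$. The Raychaudhuri equation $X\theta=-\|U\|^2-\Ric(X,X)$ gives, for every compactly supported Lipschitz function $\chi$,
\begin{equation}\label{bochner}
\int\chi\big(\|U\|^2+\Ric(X,X)+1\big)\,dV=\int\big(\chi(\theta^2+1)+\theta\,X\chi\big)\,dV .
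\end{equation}

For a rate $\Theta$, the function $\omega$ is increasing and concave. For $c\in(0,1]$ and $q\in(0,1)$ we have
\begin{equation}\label{dini}
\sum_{j\ge0}\sqrt{q^js\,\Theta(cq^js)}\le C(c,q)\,\omega(s).
\end{equation}
Indeed, the $j$-th term is at most a constant times the integral of $\sqrt{\Theta(t)/t}$ over $[cq^{j+1}s,cq^js]$.

In Section \ref{sec:compact} we need the H-measures of Tartar \cite[Section 1]{Tartar}; see also \cite{Gerard}. Taking real parts, they can be described as follows.

\begin{theorem}[H-measures]\label{thmH}
Let $B\subseteq\R^n$ be a ball and $u_k\rightharpoonup0$ in $L^2(B;\R^N)$. After passing to a subsequence, there are a finite measure $\mu\ge0$ on $B\times S^{n-1}$ and a measurable map $\mathsf M(y,\xi)$ into the positive semidefinite symmetric matrices of trace one with the following properties.
\begin{enumerate}[(i)]
\item $\int Qu_k\cdot u_k\,dy\to\int\tr(Q\mathsf M)\,d\mu$ for every continuous, compactly supported function $Q(y)$ with values in the symmetric matrices.
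\item If $P^j(y)$ are continuous real matrices and $\sum_j\partial_j(P^ju_k)\to0$ strongly in $H^{-1}_{loc}$, then $\sum_j\xi_jP^j\mathsf M=0$ holds $\mu$-almost everywhere.
\end{enumerate}
\end{theorem}

\section{Control of the Jacobi fields}\label{sec:jacobi}

To treat Theorems \ref{thmA} and \ref{thmC} together, we work in this section and the next under the following hypothesis on an observer $T\in T_oM$ and a rate $\Theta$. Put $\ell_w:=\min\{\ell(w),3/2\}$.

\begin{quote}
(H)\quad The set $\Nb_{1,a}(T)$ is defined. For every $w\in\Nb_{1,a}(T)$, the geodesic $c_w$ is defined and has no pair of conjugate points on $(-1,\ell_w)$, and $\theta_w(t)\ge-\Theta(\ell_w-t)$ for $0<t<\ell_w$.
\end{quote}

If $T$ is $(1,a)$-unfocused, then \eqref{trace} on $(0,2)$ shows that (H) holds with the constant rate $\Theta=\sqrt m+2m$. The assumptions (a) and (b) of Theorem \ref{thmC} also imply (H). In that case the scaling to $r=1$ replaces $\Theta$ by $\max\{1,r\Theta(r\,\cdot)\}$, which changes $\omega$ at most by a bounded factor.

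From now on, $C$ and $c$ denote positive constants which depend only on $n$, $a$ and $\Theta$.

\begin{lemma}[No collimation]\label{jacobi}
Let $w\in\Nb_{1,a}(T)$ and $\ell_w>3/4$. For $1/2\le t<\ell_w$,
\[
|\theta_w(t)|\le C\,\Theta(\ell_w-t)\qquad\text{and}\qquad|A_w(t)^{-1}|\le C .
\]
\end{lemma}

\begin{proof}
The first bound follows from (H), \eqref{trace} and $\Theta\ge1$.

For the second, we first use that $c_w$ extends to the past. Let $V$ be the Riccati solution obtained from the matrix Jacobi field vanishing at $-1/2$. It is defined on $(-1/2,3/4)$. By \eqref{trace} and \eqref{L2}, $\int_0^{1/2}|V|^2\le C$. Let $B$ solve $B'=VB$, $B(0)=I$. Then $B''+RB=0$, and Gronwall's inequality gives $|B|+|B^{-1}|\le C$ on $[0,1/2]$. Since $V$ is symmetric,
\[
A_w(t)=B(t)\int_0^t(B^{\top}B)^{-1}\,ds ;
\]
both sides solve the Jacobi equation with the same initial values. At $t=1/2$ the integral is a symmetric matrix bounded below by $cI$. Hence $|A_w(1/2)^{-1}|\le C$.

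Now put $U=A_w'A_w^{-1}$ and $I_j=[1/2,\ell_w)\cap[\ell_w-2^{1-j},\ell_w-2^{-j}]$ for $j\ge1$. These intervals cover $[1/2,\ell_w)$. By \eqref{L2} and the first bound, $\int_{I_j}|U|^2\le C\Theta(2^{-j})$. The Cauchy--Schwarz inequality and \eqref{dini} give
\[
\int_{1/2}^{\ell_w}|U|\,dt\le C\sum_{j\geq1}\sqrt{2^{-j}\Theta(2^{-j})}\le C .
\]
As $(A_w^{-1})'=-A_w^{-1}U$, another application of Gronwall's inequality finishes the proof.
\end{proof}

\section{H\"older continuity of the metric}\label{sec:metric}

We construct the chart by a continuity argument. As long as the metric is close to $\eta$ in distance coordinates, it satisfies a H\"older estimate, and on a small set this forces it to be even closer to $\eta$.

\subsection{Distance coordinates}

Let $e_0=T,e_1,\dots,e_m$ be an orthonormal basis of $T_oM$. Put $v_0=e_0$ and $v_i=\cosh(a)e_0+\sinh(a)e_i$ for $i\ge1$. For $i=0,\dots,m$ define
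\begin{gather*}
p_i:=c_{v_i}(-1),\qquad w_i:=\dot c_{v_i}(-1),\\
\Omega_i:=\{tw\mid w\in T_{p_i}M\text{ an observer},\ \angle(w,w_i)<a,\ 3/4<t<\ell_w\}.
\end{gather*}
The set $\Omega_i$ is open, and $\exp_{p_i}$ is a local diffeomorphism on it by (H). Hence the fibre product
\[
Z:=\{z=(z_0,\dots,z_m)\in\Omega_0\times\dots\times\Omega_m\mid\exp_{p_0}z_0=\dots=\exp_{p_m}z_m\}
\]
is an $n$-manifold, and the common value defines a local diffeomorphism $\pi:Z\to M$. We equip $Z$ with $\pi^*g$, which we again call $g$. The point $z_*:=(w_0,\dots,w_m)$ lies over $o$.

Writing $z_i=tw$ as above, put $f_i(z):=t$. By the Gauss lemma, $X_i:=-\nabla f_i$ is the field of observers which corresponds to the radial field on $\Omega_i$. Moreover $\theta_i:=\dv X_i$ equals $\theta_w(t)$ at $z$. We set $U_i:=\nabla X_i$. If the geodesics in (H) are maximizing, then
\begin{equation}\label{dist}
f_i=d(p_i,\pi(\cdot)).
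\end{equation}

Define $F=(y^0,\dots,y^m):Z\to\R^n$ by
\[
y^0:=f_0-1,\qquad y^i:=\frac{\cosh(a)(f_0-1)-(f_i-1)}{\sinh(a)}\quad(i\ge1),
\]
and let $G$ be the matrix with entries $g(\nabla y^j,\nabla y^l)$. Since $X_i(z_*)=v_i$, the covectors $dy^j$ at $z_*$ are dual to $e_0,\dots,e_m$. So $F(z_*)=0$ and $G(z_*)=\eta$. On the open set
\[
Z':=\{z\in Z\mid|G(z)-\eta|<1/100\}
\]
the map $F$ is a local diffeomorphism.

\begin{definition}[Sections and fat sets]\rm
A \emph{section} over a convex set $K\ni0$ is a continuous map $\sigma=(\sigma_0,\dots,\sigma_m):K\to Z'$ with $\sigma(0)=z_*$ and $F\circ\sigma=\operatorname{id}$. A compact convex set of diameter $D\in(0,1]$ is \emph{fat} if it contains a ball of radius $D/40$.
\end{definition}

Since $F|_{Z'}$ is a local diffeomorphism, there is a section over a small ball, and a section over a given $K$ is unique. For the same reason, a section over a compact set extends to a smooth section over a neighbourhood.

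\subsection{Uniform estimates}

Let $\sigma$ be a section over a convex set with non-empty interior. We use it to regard $g$, $G$, $X_i$, $U_i$ and $\theta_i$ as functions of $y$. Then $G$ is the inverse of the matrix of $g$, so $|g-\eta|\le1/50$ and $dV$ is comparable to Lebesgue measure.

The $f_i$ are fixed affine functions of $y$ with linearly independent differentials. Hence the vectors $X_i=-G\,df_i$ form a bounded basis with bounded dual basis. The Riemannian metric $h_i:=g+2\,df_i\otimes df_i$ has bounded entries and determinant $|\det g|$. It is therefore uniformly equivalent to the Euclidean metric.

\begin{lemma}[Pointwise estimates]\label{pointwise}
On the domain of $\sigma$,
\[
|\partial G|^2+|\Ric|\le C+C\sum_i\big(\|U_i\|^2+\Ric(X_i,X_i)+1\big).
\]
Moreover, if $\sigma_i(y)=t(y)w(y)$, then $t$ and $w$ are $C$-Lipschitz, the latter with respect to the hyperbolic angle.
\end{lemma}

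\begin{proof}
The entries of $G$ are constant linear combinations of the functions $g(X_i,X_j)$, and
\[
\partial_l\,g(X_i,X_j)=g(U_i\partial_l,X_j)+g(X_i,U_j\partial_l).
\]
This gives $|\partial G|\le C\sum_i\|U_i\|$.

The form $S:=\Ric-g$ is non-negative on timelike vectors. For $|e|=1$ and $0<\tau\le c$ the vectors $X_i\pm\tau e$ are timelike. Hence $2\tau|S(X_i,e)|\le S(X_i,X_i)+\tau^2|S|$. Since the basis $X_i$ has a bounded dual basis,
\[
|S|\le C\tau^{-1}\sum_iS(X_i,X_i)+C\tau|S| .
\]
A small fixed $\tau$ absorbs the last term. As $S(X_i,X_i)=\Ric(X_i,X_i)+1$, the first claim follows.

Finally, $t=f_i$ is affine. The differential of $(t,w)\mapsto\exp_{p_i}(tw)$ sends $(\dot t,\dot w)$ to the $h_i$-orthogonal sum $\dot tX_i+A_w(t)\dot w$. By Lemma \ref{jacobi}, $|\dot w|\le C|\dot y|$. The domain is convex, so $w$ is $C$-Lipschitz.
\end{proof}

\begin{lemma}[Energy on balls]\label{energy}
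If $s\le1$ and $B_{3s}(y)$ lies in the domain of $\sigma$, then
\[
\int_{B_s(y)}\big(|\partial G|^2+|\Ric|\big)\le Cs^{n-1}\Theta(cs).
\]
\end{lemma}

\begin{proof}
An integral curve of $X_i$ starting in $B_{2s}(y)$ stays in $B_{3s}(y)$ for time $cs$, and $\sigma_i$ maps it to a radial segment in $\Omega_i$. So at a point of $B_{2s}(y)$ with $\sigma_i=tw$ we have $\ell_w-t\ge cs$. Lemma \ref{jacobi} gives $|\theta_i|\le C\Theta(cs)$ on $B_{2s}(y)$.

Apply \eqref{bochner} with a function $0\le\chi\le1$ which is supported in $B_{2s}(y)$, equals $1$ on $B_s(y)$, and has $|\partial\chi|\le2/s$. The integrand on the left is non-negative. The right-hand side is at most
\[
Cs^n\Theta(cs)^2+Cs^{n-1}\Theta(cs)\le Cs^{n-1}\Theta(cs),
\]
because $s\Theta(cs)\le C\omega(1)^2$ by \eqref{dini}. We conclude with Lemma \ref{pointwise}.
\end{proof}

The next lemma is Morrey's growth argument. We arrange it so that only interior balls are used, since nothing is known beyond the domain of $\sigma$.

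\begin{lemma}[Oscillation on fat sets]\label{osc}
If a fat set $K$ of diameter $D$ lies in the domain of $\sigma$, then $|G(y)-G(y')|\le C\omega(D)$ for all $y,y'\in K$.
\end{lemma}

\begin{proof}
Let $B_{D/40}(y_0)\subseteq K$ and fix $y\in K$. With $q=239/240$, put
\[
y_j:=y+q^j(y_0-y),\qquad s_j:=q^jD/120,\qquad B^j:=B_{s_j}(y_j).
\]
By convexity, $B_{3s_j}(y_j)\subseteq K$. Let $G_j$ be the mean of $G$ over $B^j$. The Poincar\'e inequality and Lemma \ref{energy} yield
\[
\frac1{|B^j|}\int_{B^j}|G-G_j|\le C\sqrt{s_j\Theta(cs_j)} .
\]
Since $|y_j-y_{j+1}|\le s_j/2$, the intersection $B^j\cap B^{j+1}$ contains a ball of radius $s_j/2$. So $|G_j-G_{j+1}|$ is at most a constant times the sum of these bounds for $j$ and $j+1$. By continuity, $G_j\to G(y)$. Summing with \eqref{dini} gives $|G(y)-G_0|\le C\omega(D)$, and $G_0$ does not depend on $y$.
\end{proof}

\begin{lemma}[Continuation of sections]\label{cont}
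There is $\delta_0\in(0,1]$, depending only on $n$, $a$ and $\Theta$, with the following property. Let $K\ni0$ be a fat set of diameter at most $\delta_0$. Suppose that there is a section over $sK$ for every $s<1$. Then the maps $\sigma_i$ extend continuously to maps $K\to T_{p_i}M$. If each extension takes values in the domain of $\exp_{p_i}$, then together they form a section over $K$.
\end{lemma}

\begin{proof}
The sets $sK$ are nested, their union is dense in $K$, and the sections agree by uniqueness. By Lemma \ref{pointwise} the $\sigma_i$ are uniformly Lipschitz, so they extend to $K$. Choose $\delta_0$ so small that Lemmas \ref{pointwise} and \ref{osc} give, on every $sK$,
\[
|t-1|\le1/8,\qquad\angle(w,w_i)\le a/2,\qquad|G-\eta|\le1/200,
\]
where $\sigma_i=tw$. The first two bounds persist on $K$. If $\sigma_i(y)$ lies in the domain of $\exp_{p_i}$, it therefore lies in $\Omega_i$. By continuity, $\sigma(y)\in Z$, $F(\sigma(y))=y$ and $|G(\sigma(y))-\eta|\le1/200$. So $\sigma(y)\in Z'$.
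\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $T$ be $(1,a)$-unfocused. Then (H) holds with a constant rate depending only on $n$, and $\omega(s)=C\sqrt s$. Put $\delta:=\delta_0/6$. The radii $s\in(0,3\delta]$ for which there is a section over $\overline B_s$ form a non-empty interval, open in $(0,3\delta]$. It is also closed, by Lemma \ref{cont}, because $\ell(w)\ge2$ for all $w\in\Nb_{1,a}(T)$. So there is a section $\sigma$ over $\overline B_{3\delta}$.

Let $\Phi$ be the restriction of $\pi\circ\sigma$ to $B_\delta$. It is a local diffeomorphism with $d\Phi_0(\partial_j)=e_j$. For $y\ne y'$ in $B_\delta$, apply Lemma \ref{osc} to the closed ball of radius $|y-y'|$ about $y$. This gives \eqref{holder}. If $B_s(y)\subseteq B_\delta$, then $B_{3s}(y)\subseteq B_{3\delta}$, and Lemma \ref{energy} gives \eqref{morrey}.

Now let $T$ be $(1,a)$-maximal. By \eqref{dist}, the point $y$ is determined by the numbers $d(p_i,\pi(\sigma(y)))$. Hence $\pi\circ\sigma$ is injective and $\Phi$ is an embedding.

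Finally, consider a future causal curve from $\Phi(y)$ to $\Phi(y')$. The functions $d(p_i,\cdot)$ are non-decreasing along it. So at each of its points in $\pi(\sigma(\overline B_\delta))$, the value of $f_i$ lies between $f_i(y)$ and $f_i(y')$, and the coordinates are bounded by $C\max\{|y|,|y'|\}$. If this is less than $\delta$, the curve cannot reach the boundary of the chart.
\end{proof}

\section{Compactness}\label{sec:compact}

For a smooth metric and a smooth, compactly supported vector field $Y$, integration by parts gives
\begin{equation}\label{yano}
\int\Ric(Y,Y)\,dV=\int\big((\dv Y)^2-\tr(\nabla Y\circ\nabla Y)\big)\,dV .
\end{equation}
By smoothing, this remains true for the distribution $\Ric(g)\,dV_g$ when $g\in C^0\cap H^1$. By polarization, it determines that distribution.

\begin{proof}[Proof of Theorem \ref{thmB}]
Part (i) and the existence of $\mathcal S$ follow from \eqref{holder} and \eqref{morrey}. Put $h_k:=g_k-g$, and let $\Gamma_k$ and $\Gamma$ be the Christoffel symbols of $g_k$ and $g$. Since $g_k\to g$ uniformly and $\partial g_k$ is bounded in $L^2$,
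\begin{equation}\label{gamma}
(\Gamma_k-\Gamma)^l_{ij}=\tfrac12g^{lb}\big(\partial_i(h_k)_{bj}+\partial_j(h_k)_{bi}-\partial_b(h_k)_{ij}\big)+o(1)\quad\text{in }L^2 .
\end{equation}

We first show that $h_k$ solves the linearized vacuum equations to leading order. The expression
\[
(E_k)_{ij}:=\partial_l(\Gamma_k)^l_{ij}-\partial_i(\Gamma_k)^l_{lj}
\]
differs from $\Ric(g_k)$ by terms quadratic in $\Gamma_k$. Let $\chi$ be a cutoff function. By \eqref{morrey}, $\int_{B_s(y)}|\chi E_k|\le C_\chi s^{n-1}$ for all balls. The Littlewood--Paley piece of $\chi E_k$ at frequency $2^j$ is therefore $O(1)$ in $L^1$ and $O(2^j)$ in $L^\infty$, hence $O(2^{j/2})$ in $L^2$. So $\chi E_k$ is bounded in $H^{-3/4}$, and $(E_k)$ is precompact in $H^{-1}_{loc}$. Since $\Gamma_k\rightharpoonup\Gamma$ in $L^2$, we conclude that
\begin{equation}\label{linric}
\partial_l(\Gamma_k-\Gamma)^l_{ij}-\partial_i(\Gamma_k-\Gamma)^l_{lj}\to0\quad\text{strongly in }H^{-1}_{loc}.
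\end{equation}

Apply Theorem \ref{thmH} to $u_k=\partial h_k$. In what follows, traces, inner products $\langle\cdot,\cdot\rangle$ and the raising of indices refer to $g(y)$. Since $u_k$ is curl free, the range of $\mathsf M(y,\xi)$ consists of tensors $\xi\otimes h$ with $h$ symmetric. By \eqref{gamma} and \eqref{linric}, these $h$ satisfy
\begin{equation}\label{symbol}
\langle\xi,\xi\rangle\,h=\xi\otimes\zeta+\zeta\otimes\xi,\qquad\text{where }\zeta:=h(\xi,\cdot)-\tfrac12(\tr h)\,\xi .
\end{equation}

Now write \eqref{yano} for $g_k$ and for $g$, and subtract. The terms linear in $\Gamma_k-\Gamma$ tend to zero by weak convergence. In the limit we are left with
\begin{equation}\label{defect}
\int\mathcal S(Y,Y)-\int\Ric(g)(Y,Y)\,dV_g=\lim_{k\to\infty}\int Q_Y(\partial h_k)\,dV_g .
\end{equation}
Here $Q_Y$ is the quadratic form $(\tr N)^2-\tr N^2$, where $N$ is the main term of \eqref{gamma} contracted with $Y^j$. On $\xi\otimes h$ we have
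\[
2N_{bi}=\xi(Y)h_{bi}+\xi_i(hY)_b-\xi_b(hY)_i ,
\]
and so
\[
4Q_Y(\xi\otimes h)=\xi(Y)^2\big((\tr h)^2-\langle h,h\rangle\big)+2\langle\xi,\xi\rangle\langle hY,hY\rangle-2h(\xi,Y)^2 .
\]

Suppose first that $\langle\xi,\xi\rangle\ne0$. By \eqref{symbol}, $h=\xi\otimes b+b\otimes\xi$ for some covector $b$. Inserting
\begin{gather*}
\tr h=2\langle\xi,b\rangle,\qquad\langle h,h\rangle=2\langle\xi,\xi\rangle\langle b,b\rangle+2\langle\xi,b\rangle^2,\qquad hY=b(Y)\xi+\xi(Y)b
\end{gather*}
shows that $Q_Y(\xi\otimes h)=0$.

If $\xi$ is null, then \eqref{symbol} says that $\zeta=0$. Complete $L=\xi^\sharp$ to a null frame $L,\underline L,\mathsf e_1,\dots,\mathsf e_{n-2}$ with $\langle L,\underline L\rangle=-1$. Then $h(L,L)=h(L,\mathsf e_\alpha)=0$ and $h(L,\underline L)=-\frac12\tr h$. Therefore
\[
e(h):=\langle h,h\rangle-\tfrac12(\tr h)^2=\sum_{\alpha,\beta}h(\mathsf e_\alpha,\mathsf e_\beta)^2\ge0,\qquad 4Q_Y(\xi\otimes h)=-\xi(Y)^2\,e(h).
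\]

Write $\mathsf M=\sum_\iota(\xi\otimes h_\iota)^{\otimes2}$. The sum $\sum_\iota e(h_\iota)$ is a linear function of $\mathsf M$ with continuous coefficients, so it is bounded and measurable. Let $\nu$ be the restriction of $\frac14\sum_\iota e(h_\iota)\,|\det g|^{1/2}\mu$ to the null covectors. By Theorem \ref{thmH}(i), the limit in \eqref{defect} equals $-\int\xi(Y)^2\,d\nu$. This proves (ii).

A continuous vector field $Y$ which is timelike for $g$ is, on compact sets, timelike for $g_k$ when $k$ is large. So $\mathcal S(Y,Y)\ge g(Y,Y)\,dV_g$ as measures, and the same holds for $\Ric(g)(Y,Y)\,dV_g$ because $\nu\ge0$. In vacuum, $\mathcal S=0$.
\end{proof}

\section{Extension across an incomplete geodesic}\label{sec:ext}

In the situation of Theorem \ref{thmC}, a section cannot exist over a whole ball. We use global hyperbolicity to show that it exists below a Lipschitz graph, and that this graph lies on the boundary of the spacetime.

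The constant $\delta:=\delta_0/2$ from Lemma \ref{cont} does not depend on the observer. We may thus fix $T=\dot\gamma(t_k)$ with $\ell(T)=b-t_k<\delta$, and we use the notation of Section \ref{sec:metric} for this observer. Put
\begin{gather*}
\mathcal K:=\{y\mid|\vec y|\le y^0/2\},\qquad W:=\{y\mid|\vec y|<y^0/4,\ y^0<\delta\},\\
K_y:=\mathcal K\cap(y-\mathcal K).
\end{gather*}
For $y\in W$, the set $K_y$ has diameter at most $2y^0$ and contains $B_{y^0/20}(y/2)$. So it is fat, and $K_{sy}=sK_y$. The non-zero vectors of $\mathcal K$ are future timelike for the metric on the domain of any section. Define
\[
\mathcal D:=\{y\in W\mid\text{there is a section over }K_y\}.
\]
This set is open and contains all points of $W$ near $0$. Since $y'\in K_y$ implies $K_{y'}\subseteq K_y$,
\begin{equation}\label{past}
y\in\mathcal D\quad\Longrightarrow\quad W\cap(y-\mathcal K)\subseteq\mathcal D .
\end{equation}
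By uniqueness the sections fit together to a map $\sigma$ on $\bigcup_{y\in\mathcal D}K_y$. We put $\Phi:=\pi\circ\sigma$. On $\mathcal D$ it is a local diffeomorphism. It is injective by \eqref{dist}.

\begin{lemma}[The chart ends only where the spacetime ends]\label{proper}
Suppose that $y_j\in\mathcal D$, $y_j\to y\in W$ and $\Phi(y_j)\to x\in M$. Then $y\in\mathcal D$.
\end{lemma}

\begin{proof}
Let $s<1$. For large $j$ we have $y_j-sy\in\mathcal K$, so $K_{sy}\subseteq K_{y_j}$. Hence there is a section over $sK_y$. Straight segments ending at $y_j$ show that $\Phi(K_{sy})\subseteq J^-(\Phi(y_j))$, and so $\Phi(K_{sy})\subseteq J^-(x)$. Thus for $y'\in K_{sy}$ the geodesic $\tau\mapsto\exp_{p_i}(\tau\sigma_i(y'))$, $0\le\tau\le1$, lies in the compact set $J^+(p_i)\cap J^-(x)$.

Let $z_i$ be a limit of such vectors $\sigma_i(y')$. The geodesic with initial velocity $z_i$ lies in the same compact set for all $\tau\in[0,1]$ at which it is defined. An inextendible causal curve cannot stay in a compact set, so this geodesic is defined on $[0,1]$. Lemma \ref{cont} now gives a section over $K_y$.
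\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We first locate the endpoint of $\gamma$. The field $X_0=-G\,dy^0$ has $X_0^0=1$ and $|\vec X_0|\le1/100$. Let $y:[0,\tau_*)\to\mathcal D\cup\{0\}$ be its maximal integral curve starting at $0$. Then $\Phi(y(\tau))=c_T(\tau)$, so $\tau_*\le\ell(T)<\delta$. As $\tau\uparrow\tau_*$, the curve converges to a point $y_*\in W$, and $y_*\notin\mathcal D$ by maximality. By Lemma \ref{proper}, $c_T(\tau)$ has no limit in $M$ as $\tau\uparrow\tau_*$. Hence $\tau_*=\ell(T)$.

Since $y_*\in W\cap\partial\mathcal D$, property \eqref{past} shows that near $y_*$
\[
\mathcal D=\{y\mid y^0<\psi(\vec y)\}
\]
for a $2$-Lipschitz function $\psi$ with $\psi(\vec y_*)=y_*^0$. For small $\kappa>0$ let
\[
O:=\{y\mid|\vec y-\vec y_*|<\kappa,\ |y^0-\psi(\vec y)|<\kappa\}.
\]

Next we estimate $G$ up to the graph of $\psi$. Let $y,y'\in O\cap\mathcal D$ be distinct, $s=|y-y'|$ and $y''=y-(6s,\vec0)$. If $\kappa$ is small, then $y''$, $y-y''$ and $y'-y''$ belong to $W$. The fat sets $y''+K_{y-y''}\subseteq K_y$ and $y''+K_{y'-y''}\subseteq K_{y'}$ have diameter at most $14s$ and share the point $y''$. By Lemma \ref{osc} and the concavity of $\omega$,
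\[
|G(y)-G(y')|\le C\omega(|y-y'|).
\]
So $G$ extends continuously to the graph. We extend it to $O$ as an even function under the bi-Lipschitz reflection $(y^0,\vec y)\mapsto(2\psi(\vec y)-y^0,\vec y)$. The extension $\tilde G$ has modulus of continuity $C\omega$ and satisfies $|\tilde G-\eta|\le1/100$. Its inverse is a Lorentzian metric on $O$, time-oriented by $\partial_0$.

Suppose that $\Theta$ is constant. Then $|\theta_i|\le C$ on $\mathcal D$ by Lemma \ref{jacobi}. Let $\chi_0\ge0$ be a cutoff function which equals $1$ on $O$ and is supported in the neighbourhood where $\mathcal D$ is a subgraph. Apply \eqref{bochner} with
\[
\chi_j:=\chi_0\cdot\min\big\{1,\big(j(\psi(\vec y)-y^0)-1\big)_+\big\}.
\]
These functions have compact support in $\mathcal D$ and increase to $\chi_0$ there, and $\int|\partial\chi_j|$ is bounded independently of $j$. Monotone convergence and Lemma \ref{pointwise} give $G\in H^1(O\cap\mathcal D)$. Even reflection across a Lipschitz graph preserves $H^1$, so $\tilde G\in H^1(O)$.

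Finally, let $\tilde M$ be obtained by gluing $O$ to $M$ along the open embedding $\Phi:O\cap\mathcal D\to M$. By Lemma \ref{proper}, the graph of this map is closed in $O\times M$. Hence $\tilde M$ is Hausdorff, and it is a smooth connected manifold. The metrics $g$ and $\tilde G^{-1}$ and their time orientations agree on the overlap. They define the required extension, and $y_*\in\tilde M\setminus M$ is the future endpoint of $\gamma$.
\end{proof}

\appendix

\section{Optimality of the exponent}\label{app}

On $(-1,1)\times\R^3$, with coordinates $(u,\underline u,x_1,x_2)$, consider the plane wave
\[
g=-2\,du\,d\underline u+L(u)^2\big(e^{2\beta(u)}dx_1^2+e^{-2\beta(u)}dx_2^2\big).
\]
Its Ricci tensor is $-2(L''/L+\beta'^2)\,du^2$. Given a smooth $\beta$ with $\int_{-1}^1\beta'^2\le1/2$, let $L$ solve $L''=-\beta'^2L$ with $L(0)=1$ and $L'(0)=0$. Then $1-|u|/2\le L\le1$, and $g$ is vacuum.

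Put $H_\pm(u):=\int_0^uL^{-2}e^{\mp2\beta}$. Along a timelike geodesic, $u$ is an affine parameter, $x_1$ is an affine function of $H_+(u)$, and $x_2$ is an affine function of $H_-(u)$. The geodesic exists as long as $|u|<1$. Two applications of the Cauchy--Schwarz inequality to the length of a causal curve show that every timelike geodesic is maximizing, and that
\begin{equation}\label{pw}
d^2=\Delta u\Big(2\Delta\underline u-\frac{(\Delta x_1)^2}{\Delta H_+}-\frac{(\Delta x_2)^2}{\Delta H_-}\Big)
\end{equation}
for chronologically related points.

Let $T=(\partial_u+\partial_{\underline u})/\sqrt2$ at the origin. The covector $du$ is null and parallel. So $du(\dot c)$ is constant along geodesics, and it changes by a factor of at most $e$ between observers at angle at most $1$. Hence all geodesics in the definition of $(r,1)$-maximality stay in $\{|u|\le14r\}$. Thus $T$ is $(1/20,1)$-maximal, for every such $\beta$.

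\begin{proof}[Proof of Proposition \ref{propD}]
Fix an even function $\phi\in C_c^\infty(-1,1)$ with $\int\phi'^2\le1/2$ and $I:=\int_0^1\phi>0$. Let $g_\ep$ be the plane wave with $\beta(u)=\sqrt\ep\,\phi(u/\ep)$. Then $H:=H_+$ is odd. With $H_j:=H(j\ep)$ we have
\[
H_j=\ep\big(j-2I\sqrt\ep+O(\ep)\big)\quad(j=1,2),\qquad\varkappa:=H_2/H_1=2+2I\sqrt\ep+O(\ep).
\]
Consider the points
\[
q_0=0,\qquad q_{\pm1}=\pm\big(\ep,\ \ep+H_1/8,\ H_1/2,\ 0\big),\qquad q_{\pm2}=\pm(2\ep,2\ep,0,0).
\]
For $j=1,2$, the origin is the midpoint of the geodesic from $q_{-j}$ to $q_j$. For $i<j$ and small $\ep$, the separation $d_{i,j}:=d(q_i,q_j)$ is comparable to $\ep$. The geodesic from $q_i$ to $q_j$, parametrized on $[0,1]$, has velocity $O(\ep)$.

We measure the failure of the parallelogram law. By \eqref{pw},
\begin{align*}
\mathcal E&:=d_{-2,-1}^2+d_{-2,1}^2+d_{-1,2}^2+d_{1,2}^2-d_{-2,2}^2-d_{-1,1}^2\\
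&\phantom{:}=\frac{\ep H_1}2\Big(2-\frac1{\varkappa-1}-\frac3{\varkappa+1}\Big)=\frac43I\ep^{5/2}+O(\ep^3).
\end{align*}

Now pass to the coordinates $\Psi_\ep$, and let $y_i$ be the coordinates of $q_i$. For a suitable $C$, the above geodesics lie in $B_{C\ep}$ and have velocity $O(\ep)$. Let $\varsigma$ be the oscillation of $\Psi_\ep^*g_\ep$ on this ball; we may assume $\varsigma\le\sqrt\ep$. Let $\mathsf g$ be the constant metric $(\Psi_\ep^*g_\ep)(0)$, which is bounded and has bounded inverse. We write $\mathsf g(y)$ for $\mathsf g(y,y)$.

The geodesic from $q_i$ to $q_j$ is $\mathsf g$-timelike, with $\mathsf g$-length $d_{i,j}+O(\varsigma\ep)$. By the reverse triangle inequality, $y_j-y_i$ is $\mathsf g$-timelike with at least this length. The straight segment from $y_i$ to $y_j$ is then timelike for $g_\ep$, and it gives the opposite inequality. Hence
\begin{equation}\label{flat}
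d_{i,j}^2=-\mathsf g(y_j-y_i)+O(\varsigma\ep^2).
\end{equation}

Put $P_j:=y_j+y_{-j}$ and $R_j:=y_j-y_{-j}$ for $j=1,2$. Since $y_0=0$ and $d_{-j,0}=d_{0,j}=d_{-j,j}/2$, equation \eqref{flat} shows that $\mathsf g(P_j)$ and $\mathsf g(P_j,R_j)$ are $O(\varsigma\ep^2)$. The vector $R_j/\ep$ is bounded and uniformly timelike, so $|P_j|^2=O(\varsigma\ep^2)$.

For any quadratic form, the sum of its values on the four sides of a quadrilateral exceeds the sum on the two diagonals by its value on $P_2-P_1$. Therefore
\[
\mathcal E=-\mathsf g(P_2-P_1)+O(\varsigma\ep^2)=O(\varsigma\ep^2).
\]
Comparing the two expressions for $\mathcal E$ gives $\varsigma\ge c\sqrt\ep$.
\end{proof}

\begin{remark}\rm
\begin{enumerate}[(i)]
\item The charts of Theorem \ref{thmA} are admissible choices of $\Psi_\ep$. Indeed, $X_0$ has bounded components in both coordinate systems, so both Euclidean metrics are uniformly equivalent to $h_0$.
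\item The vacuum waves with $\beta(u)=\sin(ku)/(2k)$ converge uniformly to a plane wave with $\Ric=\frac14du^2$; examples of this kind are classical \cite{Burnett}. So null dust does arise in limits of vacuum spacetimes with a uniform bound on the cut time.
\end{enumerate}
\end{remark}

\end{document}
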